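\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wh}{\widehat}
\newcommand{\dfn}[1]{\textbf{#1}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\sq}{sq}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Th}{Th}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Diffeomorphism Types of Lagrangian Fillings]{Diffeomorphism Types of Lagrangian Fillings via Generating Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sabloff and Traynor associated a long exact sequence to a Lagrangian cobordism with a generating family, and deduced that the generating family on the boundary determines the cohomology of a filling. We lift their sequence to a gluing theorem for spaces with $\zz_2$-equivariant fundamental classes. For Legendrians in $\rr^{2m-1}$, $m\geq 5$, we deduce that the generating family determines an $\lfloor m/3\rfloor$-connected filling up to diffeomorphism. This range is sharp in infinitely many dimensions: with one degree less of connectivity, a single generating family can have two fillings that are not homotopy equivalent. The argument that removes the surgery obstruction also shows that no exotic $7$-sphere has a Lagrangian embedding in $T^*S^7$.
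\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and Questions}

A Legendrian submanifold constrains the topology of the Lagrangians that it bounds. Sabloff and Traynor \cite[Theorem 1.1]{ST} proved that an orientable Lagrangian cobordism $L$ from $\Lambda_-$ to $\Lambda_+$, with a generating family that restricts to $f_\pm$ at the ends, gives an exact sequence in generating family cohomology:
\begin{equation}\label{eqn:les}
\cdots\to GH^k(f_-)\to GH^k(f_+)\to H^{k+1}(L,\Lambda_+)\to\cdots.
\end{equation}
In particular, $f_+$ determines the cohomology of a filling. The holomorphic counterparts are due to Ekholm \cite{Ek} and Dimitroglou Rizell \cite{DR} for fillings, and to Chantraine, Dimitroglou Rizell, Ghiggini, and Golovko \cite{CDGG} for cobordisms.

The hypothesis and the conclusion have both been clarified since. Li \cite{Li} showed that $f_-$ extends over an exact cobordism whenever the formal obstructions vanish; for a filling, the only obstruction is the stable Gauss map. Courte and Shende \cite{CS} classified generating families in topological terms. Tanaka and Traynor \cite{TT} showed that $f_+$ determines the stable homotopy type of $L/\Lambda_+$ when $L$ is a filling.

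Less is known about $L$ as a manifold. Fillings of particular Legendrians, such as the unknot, have been identified \cite{CDGG0}, and Floer homotopy theory constrains the bordism classes of quasi-isomorphic Lagrangians \cite{PS}. Two questions guide this paper.

\begin{quote}
\textbf{Rigidity:} When does the generating family on the boundary determine a filling up to diffeomorphism?
\end{quote}

\begin{quote}
\textbf{Flexibility:} Can one generating family have fillings of different homotopy types?
\end{quote}

We find a threshold between the two behaviors at connectivity one third of the dimension.

\subsection{Main Results}

Let $M$ be $\rr^n$ or a closed $n$-manifold. As in \cite{ST}, we write $(\Lambda_-,f_-)\prec_{(L,F)}(\Lambda_+,f_+)$ for an embedded gf-compatible Lagrangian cobordism between closed Legendrians in $J^1M$; see Section~\ref{sec:background}. We use $L$ for the compact part of the cobordism and $N$ for the fiber dimension. For a space $Z$, let $Z^+$ be its one-point compactification, and let $\wh Z=\Sigma^N(Z\sqcup\{*\})$.

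The fiber critical set of a generating family $f$ for $\Lambda$ is cut out by $N$ equations. Its Pontryagin-Thom collapse, followed by the diagonal, gives a map
\[
\varphi_\Lambda:M^+\wedge S^N\wedge S^N\to\wh\Lambda\wedge\wh\Lambda
\]
that is equivariant for the exchange of factors. In the same way, a cobordism gives a homotopy $\varphi_L$ from $\varphi_{\Lambda_+}$ to $\varphi_{\Lambda_-}$ in $\wh L\wedge\wh L$. In Section~\ref{sec:spaces} we construct a pointed complex $P(f)\supset\wh\Lambda$ with
\[
H^{k+N+1}(P(f),\wh\Lambda)=GH^k(f),
\]
together with an equivariant null-homotopy $h_f$ of $\varphi_\Lambda$ in $P(f)\wedge P(f)$. These data behave like a filling and its fundamental class, even if $\Lambda$ has no filling.

\begin{thm}\label{thm:glue}
If $(\Lambda_-,f_-)\prec_{(L,F)}(\Lambda_+,f_+)$, then there are inclusions
\[
P(f_-)\cup_{\wh\Lambda_-}\wh L\ \longrightarrow\ P(F)\ \longleftarrow\ P(f_+)
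\]
that agree on $\wh\Lambda_+$ and are stable homotopy equivalences. In $P(F)\wedge P(F)$, the null-homotopy $h_{f_+}$ is equivariantly homotopic, relative to its ends, to $\varphi_L$ followed by $h_{f_-}$.
\end{thm}

Collapsing $\wh\Lambda_+$ gives a stable cofiber sequence
\[
\wh L/\wh\Lambda_+\to P(f_+)/\wh\Lambda_+\to P(f_-)/\wh\Lambda_-,
\]
and hence an exact sequence \eqref{eqn:les} in any cohomology theory, without an orientability hypothesis. For $\Lambda_-=\emptyset$, this consequence is the theorem of \cite{TT}. The equivariant part of Theorem~\ref{thm:glue} contains unstable information, and leads to our main result.

\begin{thm}\label{thm:diffeo}
Suppose that $M$ is stably parallelizable and that $m=n+1\geq5$. Let $(L_0,F_0)$ and $(L_1,F_1)$ be $\lfloor m/3\rfloor$-connected gf-compatible fillings of $\Lambda\subset J^1M$.
\begin{enumerate}
\item If $F_0$ and $F_1$ induce equivalent generating families on $\Lambda$, then $L_0$ and $L_1$ are diffeomorphic.
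\item If $F_0$ and $F_1$ have the same ends $f_\pm$, then there is a diffeomorphism $L_0\to L_1$ that is the identity on $\Lambda$.
\end{enumerate}
\end{thm}

There is no hypothesis on $\Lambda$ or on its Reeb chords. For $m=5$, the theorem covers all simply connected fillings. In general, the connectivity of a simply connected filling can be read off from $f_+$ by Theorem~\ref{thm:glue}.

One would like to remove the connectivity hypothesis. This is impossible, even among simply connected fillings.

\begin{thm}\label{thm:examples}
Let $r\geq5$ be odd, $r\neq7$, and let $m\geq3r$. There is a closed Legendrian $\Lambda\subset\rr^{2m-1}$ with two $(r-1)$-connected gf-compatible fillings that have the same ends $f_\pm$ but are not homotopy equivalent.
\end{thm}

Thus no invariant of the pair $(\Lambda,f)$ determines the homotopy type of a filling in general. For $m\geq27$, the bound $\lfloor m/3\rfloor$ in Theorem~\ref{thm:diffeo} is optimal when it is odd, and is within one of optimal when it is even.

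\subsection{Interactions with Exotic Spheres}

Part (2) of Theorem~\ref{thm:diffeo} requires a surgery obstruction to vanish. We derive this from the duality for difference functions that appears in \cite{FR,ST}, applied to an \emph{immersed} Lagrangian of one dimension higher.

The same argument applies to a Lagrangian homotopy sphere $\Sigma\subset T^*S^n$. Abouzaid \cite{Ab} and Ekholm, Kragh, and Smith \cite{EKS} showed that $\Sigma$ bounds a parallelizable manifold for odd $n\geq5$. For general $n$, the sum $\Sigma\#\Sigma$ does so \cite{AACK,AG,PS}. These results concern $\Theta_n/bP_{n+1}$, and the problem of constraining the remaining surgery obstruction is raised in \cite[Section 1]{AACK}. The recent counterexample to the nearby Lagrangian conjecture \cite{OAI} is diffeomorphic to its base, so it leaves this problem open.

\begin{thm}\label{thm:spheres}
Let $\Sigma\subset T^*S^n$ be a Lagrangian homotopy sphere, where $n\geq7$ and $n\equiv3\pmod4$. Then $\Sigma\#\Sigma$ is diffeomorphic to $S^n$. If $n\equiv7\pmod8$, then $\Sigma$ is diffeomorphic to $S^n$.
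\end{thm}

In particular, the cotangent bundle of an exotic $7$-sphere is never symplectomorphic to $T^*S^7$.

\subsection{Open Questions}

Our arguments do not settle the following.
\begin{enumerate}
\item Can the bound in Theorem~\ref{thm:diffeo} be lowered by one when $\lfloor m/3\rfloor$ is even?
\item Does the generating family determine the fundamental group of a filling?
\item Does the element of order two in $bP_{n+1}$ have a Lagrangian embedding in $T^*S^n$ when $n\equiv3\pmod 8$?
\end{enumerate}

\subsection{Plan of the Paper}

Section~\ref{sec:background} fixes conventions. Section~\ref{sec:spaces} proves Theorem~\ref{thm:glue} and a duality lemma. Theorems~\ref{thm:diffeo}, \ref{thm:examples}, and \ref{thm:spheres} are proved in Sections~\ref{sec:diffeo}, \ref{sec:examples}, and \ref{sec:spheres}. Section~\ref{sec:examples} depends only on Section~\ref{sec:background}.

\section{Generating Family Conventions}\label{sec:background}

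A function $F(x,\eta)$ on $B\times\rr^N$ is a \dfn{generating family} if $0$ is a regular value of $\partial_\eta F$. Its fiber critical set $\Sigma_F=\{\partial_\eta F=0\}$ immerses in $T^*B$ by $(x,\partial_xF)$, and in $J^1B$ by $(x,\partial_xF,F)$. To generate an embedded submanifold means that the immersion is a diffeomorphism onto it. Two families are \dfn{equivalent} if they agree after fiber-preserving diffeomorphisms and the addition of non-degenerate quadratic forms in new variables. A family is \dfn{linear-at-infinity} if it equals a non-zero linear function $A(\eta)$ outside a compact set.

Identify the symplectization of $J^1M$ with $T^*(\rr_+\times M)$, and let $t$ be the coordinate on $\rr_+$. A \dfn{gf-compatible cobordism} is an embedded Lagrangian with a generating family $F$ such that:
\begin{itemize}
\item $F=tf_-$ near $\{t\leq t_-\}$ and $F=tf_+$ near $\{t\geq t_+\}$, where $f_\pm$ generates $\Lambda_\pm$;
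\item outside a compact subset of $[t_-,t_+]\times M\times\rr^N$, the function $F$ equals a non-zero linear function $A_t(\eta)$.
\end{itemize}
It is a \dfn{filling} if $\Lambda_-=\emptyset$.

A $t$-dependent linear change of fiber coordinates makes $A_t=tA$, and we assume this from now on. For two families with the same ends, the changes can be chosen to agree at the ends, because the stabilizer of $A$ in $GL_N^+(\rr)$ is connected. Fix a vector $v_0$ with $A(v_0)=1$.

\begin{lem}\label{lem:equiv}
If two fillings induce equivalent generating families on $\Lambda$, then they have generating families that induce the same one.
\end{lem}

\begin{proof}
Write $F=tA+F^c$, and let $q(\xi)$ be a non-degenerate quadratic form. Consider $t(A+q)+\chi(\xi/R)F^c$, where $\chi$ is a bump function equal to $1$ on the unit ball and $R$ is large. This differs from $F+tq$ by a bounded function on each slice, supported where the $\xi$-derivative is large. Moser's method therefore relates the two by a fiber-preserving diffeomorphism. The shear $\eta\mapsto\eta-q(\xi)v_0$ makes the new family equal to $tA$ at infinity. So stabilizations can be performed within our class of families, and we may assume that the positive ends satisfy $f_0\circ\Phi=f_1$ for a fiber-preserving diffeomorphism $\Phi$. Now use $F_0\circ\Phi$ and $F_1$.
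\end{proof}

\section{Generating Family Spaces}\label{sec:spaces}

In this section, an \dfn{equivalence} is a map that induces an isomorphism on integral homology. For the finite complexes below, such a map becomes a homotopy equivalence after two suspensions.

\subsection{Definitions}

We allow parameters. Let $X$ be a point, an interval, or a square, with a positive function $t$. Let $F:X\times M\times\rr^N\to\rr$ equal $tA$ outside a compact set, and put $F^c=F-tA$. Call $F$ \dfn{regular} if it generates an embedded \emph{Legendrian} over each face of $X$, including $X$ itself. Then $W=\Sigma_F$ is a compact manifold with corners.

On $Y=X\times M\times\rr^N\times\rr^N$, let $\tau$ exchange the fiber variables $\eta$ and $\eta'$. In the coordinates $e=(\eta+\eta')/2$ and $v=\eta'-\eta$, it changes the sign of $v$. We use the truncated \dfn{difference function}
\[
\delta=tA(v)+\chi(\eta,\eta')\bigl(F^c(x,\eta')-F^c(x,\eta)\bigr),\qquad \delta\circ\tau=-\delta.
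\]
Here $\chi$ is a radial bump function with small derivative that equals $1$ on a large ball. Where $\chi\neq1$, one of $\eta,\eta'$ lies outside the support of $F^c$, and the derivative of $\delta$ in that variable is close to $\pm tA$. This remains true along the linear homotopy from $\chi$ to $1$. Hence the truncation changes neither the critical points nor the cohomology of pairs of sublevel sets; compare \cite{FR}.

Write $Y(a,b]=\{a<\delta\leq b\}^+$. Since $\delta-tA(v)$ has compact support, we can choose $\omega$ so large that
\begin{equation}\label{eqn:omega}
\{-\omega<\delta\leq\omega\}=\{-\omega<tA(v)\leq\omega\}.
\end{equation}

The function $p=\int_0^1\partial_v\delta(x,e,sv)\,ds$ is even in $v$ and satisfies $\delta=\langle p,v\rangle$. Near $W$, its restriction to $\{v=0\}$ is $\partial_\eta F$. Together with a face-preserving tubular retraction $w(x,e)\in W$, we obtain coordinates $(w,p,v)$ near $W\subset\{v=0\}$. With $z=(p-v)/2$ and $z'=(p+v)/2$, we have
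\[
\delta=|z'|^2-|z|^2,\qquad\tau(w,z,z')=(w,z',z).
\]
By regularity, for small $\epsilon>0$ the only critical points with $|\delta|\leq\epsilon$, over any face, are those of $W$. Identify $S^N$ with $\{|z|<\sqrt\epsilon\}^+$. Define
\[
c:Y(-\epsilon,\epsilon]\to\wh W
\]
by $(w,z,z')\mapsto(w,z)$ on the subset $O=\{|z|<\sqrt\epsilon,\ \delta\leq\epsilon\}$ of the chart, and by the base point elsewhere.

\begin{lem}\label{lem:collapse}
The map $c$ is an equivalence over every union of faces of $X$.
\end{lem}

\begin{proof}
The set $O$ is open in $\{-\epsilon<\delta\leq\epsilon\}$, and it is a bundle of closed disks over $W\times\{|z|<\sqrt\epsilon\}$. Choose a downward gradient-like vector field that is tangent to the faces, standard in the chart, and a multiple of $v_0$ at infinity. Its flow preserves the complement of $O$ and carries it to the level $-\epsilon$ in bounded time. So the compactified complement is contractible.
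\end{proof}

\begin{defn}
The \dfn{generating family space} of $F$ is
\[
P(F)=\wh W\cup_cY(-\epsilon,\omega].
\]
\end{defn}

By Lemma~\ref{lem:collapse}, the map $Y(-\epsilon,\omega]\to P(F)$ is an equivalence. When $X$ is a point, $P(f)/\wh\Lambda=Y(\epsilon,\omega]$ has the cohomology of the pair $(\{\delta\leq\omega\},\{\delta\leq\epsilon\})$, which defines $GH^*(f)$ in \cite{ST}.

For a face of $X$, we always use the auxiliary choices restricted from $X$. We also allow $(p,v)$ to be replaced by $(p/\sqrt t,\sqrt t\,v)$. With this choice, the construction for $tf$ is exactly the construction for $f$ with levels $\epsilon/t$ and $\omega/t$.

\subsection{Equivariant Fundamental Classes}

Let $v_0$ act on $Y$ by translating $v$. Define
\begin{equation}\label{eqn:h}
h_F:(Y\times[0,\infty))^+\to P(F)\wedge P(F),\qquad (y,s)\mapsto(y-sv_0)\wedge(\tau y-sv_0),
\end{equation}
where a point with $\delta\leq-\epsilon$ is read as the base point. The values of $\delta$ at the two points have sum at most $2\|\delta-tA(v)\|_\infty$. So, for large $\omega$, both values are below $\omega$ whenever both exceed $-\epsilon$. The underlying map $Y\times[0,\infty)\to Y\times Y$ is a closed embedding. Therefore $h_F$ is well defined, continuous, and equivariant.

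At $s=0$, we obtain the map $y\mapsto c(y)\wedge c(\tau y)$ into $\wh W\wedge\wh W$. It collapses $Y^+$ onto the tube $\{|z|,|z'|<\sqrt\epsilon\}$, and then sends $(w,z,z')$ to $(w,z)\wedge(w,z')$. This is the map $\varphi_W$ of the introduction, and $h_F$ is a null-homotopy of it.

\subsection{Gluing}

\begin{proof}[Proof of Theorem~\ref{thm:glue}]
Take $X=[t_-,t_+]$. Since the Lagrangian is embedded, $\delta$ has no critical points outside $W=L$. Near $t=t_\pm$ and outside a compact set, we have $\partial_t\delta=\delta/t$. Thus there is a vector field $V$ on $\{\epsilon\leq\delta\leq\omega\}$ with $V\delta=-1$ that equals $-(t/\delta)\partial_t$ in those regions. It points inward along $\{t=t_+\}$ and $\{\delta=\omega\}$. Every trajectory leaves transversally, in bounded time, through $\{t=t_-\}$ or $\{\delta=\epsilon\}$. The flow therefore contracts
\[
\{\epsilon<\delta\leq\omega,\ t>t_-\}^+=P(F)\big/\bigl(P(f_-)\cup\wh L\bigr),
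\]
so the first inclusion is an equivalence.

Similarly, the flow of $-\tau_*V$ contracts $\{-\omega<\delta\leq-\epsilon,\ t<t_+\}^+$. This is a subcomplex of $\{-\omega<\delta\leq\omega,\ t<t_+\}^+$, which is contractible by \eqref{eqn:omega}. The quotient $\{-\epsilon<\delta\leq\omega,\ t<t_+\}^+$ is then acyclic, so the second inclusion is an equivalence.

Finally, \eqref{eqn:h} is a family of equivariant maps parametrized by the rectangle $[t_-,t_+]\times[0,\infty]$. Its four sides are $h_{f_-}$, $h_{f_+}$, $\varphi_L$, and the constant map. This is the required homotopy.
\end{proof}

\subsection{Duality}

The next lemma allows the Lagrangian generated by $F$ to have double points. Coefficients are in a field.

\begin{lem}\label{lem:duality}
Let $F$ be regular, and let $X\times M$ be oriented of dimension $2k$. The subspaces
\begin{align*}
\cA&=\im\bigl(H^{k+N}(P(F),P(F|_{\partial X}))\to H^k(W,\partial W)\bigr),\\
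\cA'&=\im\bigl(H^{k+N}(P(F))\to H^k(W)\bigr)
\end{align*}
are each other's annihilators under the cup product pairing of $W$.
\end{lem}

\begin{proof}
For $a<b$ in $\{\pm\epsilon,\pm\omega\}$, let $\cH(a,b)=H_c^{k+N}(\{a<\delta\leq b\})$. Let $\cH_0(a,b)$ be the same group over the interior of $X$. Outside a compact set, $\{a\leq\delta\leq b\}$ is a product with $[a,b]$, and the product part contributes nothing to these groups. Lefschetz duality on the compact part shows that
\[
\cH(a,b)\otimes\cH_0(-b,-a)\ni u\otimes u'\longmapsto\langle u\cup\tau^*u',[Y]\rangle
\]
is a perfect pairing. For $(a,b)=(-\epsilon,\epsilon)$, our description of $c\wedge c\tau$ identifies it, up to sign, with the pairing of $H^k(W)$ and $H^k(W,\partial W)$.

Restriction $\cH(-\epsilon,\omega)\to\cH(-\epsilon,\epsilon)$ has image $\cA'$. It is adjoint to extension by zero, so
\[
\Ann\cA'=\ker\bigl(\cH_0(-\epsilon,\epsilon)\to\cH_0(-\omega,\epsilon)\bigr).
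\]
There is a Mayer-Vietoris sequence
\[
\cH_0(-\epsilon,\omega)\to\cH_0(-\epsilon,\epsilon)\oplus\cH_0(-\omega,\omega)\to\cH_0(-\omega,\epsilon),
\]
and $\cH_0(-\omega,\omega)=0$ by \eqref{eqn:omega}. Hence the kernel above is the image of $\cH_0(-\epsilon,\omega)$, which is $\cA$.
\end{proof}

\section{Filling Diffeomorphisms}\label{sec:diffeo}

We now prove Theorem~\ref{thm:diffeo}. In the spirit of Kreck's modified surgery \cite{Kr}, we first construct a bordism between the two fillings over a space that approximates both, and then make it an $h$-cobordism. The use of equivariant diagonals to encode surgery data goes back to Ranicki's quadratic construction; see \cite{CR}.

Fix a stable framing of $M$, so that all fiber critical sets are stably framed. Put $r=\lfloor m/3\rfloor+1$. Then the $L_i$ are $(r-1)$-connected, $r\geq2$, and $m\leq3r-1$.

\subsection{Homotopy-Theoretic Tools}

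For a pointed complex $Q$, let $\bS(Q)$ be the spectrum obtained from the spaces of equivariant maps
\[
S^N\wedge S^N\to S^i\wedge Q\wedge Q,
\]
where $\zz_2$ acts trivially on $S^i$. The assignment $\gamma\mapsto\gamma\wedge\gamma$ defines a natural map $\sq:\Sigma^\infty\Omega^NQ\to\bS(Q)$.

\begin{thm}[Arone \cite{Ar}; see also {\cite[Section 1]{AK}}]\label{thm:arone}
If $Q$ is $(N+r-1)$-connected and $r\geq1$, then the homotopy fiber of $\sq$ is $(3r-1)$-connected.
\end{thm}

Indeed, $\bS(Q)$ is the second stage of Arone's convergent tower for $\Sigma^\infty\Omega^NQ$. The $j$th layer is an extended $j$th power of $\Sigma^{-N}Q$, and so is $(jr-1)$-connected.

A closed framed $m$-manifold $D$ has a stable fundamental class $S^m\to D\sqcup\{*\}$. Composing with $D\to\Omega^N\wh D$ and $\sq$ gives a map $\varphi_D:S^m\to\bS(\wh D)$. A framed manifold $W$ with boundary $D$ gives a null-homotopy $\varphi_W$ of $\varphi_D$ in $\bS(\wh W)$.

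For fiber critical sets, these are the maps of Section~\ref{sec:spaces} composed with the stable fundamental class of $X\times M$. To see this, deform $p$ linearly to $\partial_\eta F(x,e)$. The collapse onto the tube then becomes the Pontryagin-Thom collapse of $W\subset X\times M\times\rr^N$, smashed with the identity in $v$. This deformation is compatible with all faces.

\subsection{A Normal Bordism}\label{ssec:bordism}

Assume that $F_0$ and $F_1$ have the same ends. Interpolate linearly between them over the square $X=[0,1]\times[t_-,t_+]$, with the interpolation constant near $0$ and $1$. A generic compactly supported perturbation in the interior gives a regular family $F$. Its fiber critical set $W_0$ is a framed manifold with boundary
\[
D=L_0\cup(\Lambda\times[0,1])\cup L_1.
\]
We absorb the collar into $L_0$.

Put $P=P(F|_{\partial X})$. The space $P(f_-)$ is acyclic, since $f_-$ has no fiber critical points. Theorem~\ref{thm:glue} and Mayer-Vietoris then show that both inclusions $\wh L_i\to P$ are equivalences. We suspend all spaces twice, smash all equivariant maps with the identity of $S^2\wedge S^2$, and rename $N+2$ as $N$. All of the spaces are now simply connected.

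Choose a base point $x_0\in\Lambda$, and let $Q=P/\wh{\{x_0\}}$. We have obtained:
\begin{enumerate}
\item[(a)] a map $\wh D\to Q$ inducing homotopy equivalences $\Sigma^NL_i\to Q$;
\item[(b)] a null-homotopy $h$ of $\varphi_D$ in $\bS(Q)$, namely $h_{F|_{\partial X}}$;
\item[(c)] a framed manifold $W_0$ with boundary $D$.
\end{enumerate}
The next proposition uses only these data. Let $B=\Omega^NQ$, and let $\iota:D\to B$ be adjoint to the map in (a).

\begin{prop}\label{prop:bordism}
There are a simply connected framed manifold $W$ with boundary $D$, an extension $\iota_W:W\to B$ of $\iota$, and a retraction $g:W\to L_0$ such that:
\begin{enumerate}
\item $W$ is framed bordant to $W_0$ relative to $D$;
\item the image of $\varphi_W$ in $\bS(Q)$ is homotopic to $h$ relative to its ends;
\item $\iota\circ g\simeq\iota_W$, and $g|_{L_1}$ is a homotopy equivalence.
\end{enumerate}
\end{prop}

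\begin{proof}
The stable map $S^m\to\Sigma^\infty B$ defined by $(D,\iota)$, together with $h$, is an element of $\pi_m$ of the fiber of $\sq$. This group vanishes by Theorem~\ref{thm:arone}, since $m\leq3r-1$. So $h$ lifts to a null-homotopy in $\Sigma^\infty B$. The manifold $W_0$ supplies a null-homotopy of the class of $D$ in the sphere spectrum. Together they give a null-homotopy in
\[
\Sigma^\infty(B\sqcup\{*\})\simeq\Sigma^\infty B\times\Sigma^\infty S^0.
\]
The Pontryagin-Thom construction turns it into a pair $(W,\iota_W)$ satisfying (1) and (2).

These properties depend only on the framed bordism class over $B$ relative to $D$. By surgery below the middle dimension \cite[Section 3]{Kr}, we may therefore assume that $\iota_W$ is $k$-connected, where $k=\lfloor(m+1)/2\rfloor$. The Freudenthal theorem and (a) show that $\iota|_{L_i}$ is $(2r-1)$-connected. Also,
\[
k\leq m+1-k\leq\lceil3r/2\rceil\leq2r-1.
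\]
Hence $W$ is simply connected, and $(W,L_1)$ is $(k-1)$-connected. By duality, $H^j(W,L_0)$ vanishes with all coefficients for $j>m+1-k$.

The obstructions to compressing $\iota_W$ into $L_0$, relative to $L_0$, lie in the groups $H^j(W,L_0;\pi_j(B,L_0))$. The coefficients vanish for $j\leq2r-1$, and the cohomology vanishes for larger $j$. This gives $g$. By (a), $g|_{L_1}$ is a homology equivalence of simply connected spaces, and hence a homotopy equivalence.
\end{proof}

Since $g|_{L_1}$ is the identity on $\Lambda$, the map $g$ and the framing define a degree one normal map $W\to L_0\times[0,1]$ that is a homotopy equivalence on the boundary. We recall the outcome of simply connected surgery \cite{Bw}. One can make $W$ an $h$-cobordism, without changing its boundary, if a single obstruction vanishes. There is no obstruction when $m+1$ is odd. When $m+1=2k$, it is measured on $\ker(g_*:H_k(W)\to H_k(L_0))$, by the signature for even $k$ and by the Arf invariant for odd $k$.

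\subsection{The Surgery Obstruction}

\begin{prop}\label{prop:obstruction}
If $F_0$ and $F_1$ have the same ends, then the surgery obstruction of $W$ vanishes.
\end{prop}

\begin{proof}
Let $m+1=2k$. Use rational coefficients if $k$ is even and $\zz_2$ coefficients if $k$ is odd. We cap off $W$ with $P$, find a Lagrangian subspace for the resulting form, and pass to the surgery kernel.

\emph{Step 1: The form.} Let $U=\wh W\cup_{\wh D}P$ and $H=H^{k+N}(U)$. The null-homotopy $h$ is defined in $\bS(P)$, so $\varphi_W$ and $h$ form a class $[U]\in\pi_{2k}\bS(U)$. Evaluating on the underlying stable map $S^{2k+2N}\to U\wedge U$ gives a symmetric bilinear form $\langle\ ,\ \rangle$ on $H$.

Let $j:H^k(W,D)\to H$ be induced by collapsing $P$, and let $\rho:H\to H^k(W)$ be restriction. Since $h$ takes values in $P\wedge P$, we have, up to a fixed sign,
\begin{equation}\label{eqn:pairing}
\langle jx,z\rangle=\langle x\cup\rho z,[W]\rangle.
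\end{equation}
A class in $\ker\rho$ vanishes on $\wh L_0$, and hence on $P$. Thus $\ker\rho\subset\im j$.

For odd $k$, let $K=K(\zz_2,k+N)$. Theorem~\ref{thm:arone} identifies $\pi_{2k}\bS(K)$ with $\pi^s_{2k}(K(\zz_2,k))$, which is $\zz_2$ by Brown \cite{Br}. For $z\in H=[U,K]$, put $q(z)=z_*[U]$. The identity
\[
q(z+z')=q(z)+q(z')+\langle z,z'\rangle
\]
can be checked in $\pi_{2k}\bS(K\times K)=\pi_{2k}^s(\Omega^NK\times\Omega^NK)$, where it is Brown's formula. By construction, $q\circ j$ is Brown's quadratic form for the framed manifold $W$. On the surgery kernel, this is the form that defines the Arf invariant \cite{Br}.

By naturality, if a map $U\to U'$ sends $[U]$ to zero, then both $\langle\ ,\ \rangle$ and $q$ vanish on the image of $H^{k+N}(U')$. We use two such maps.

\emph{Step 2: A Lagrangian subspace.} Let $Z$ be a framed bordism with $\partial Z=W_0\cup_DW$, and consider the inclusion
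\[
\alpha:U\to P'=P(F)\cup_{\wh W_0}\wh Z.
\]
In $\bS(P')$, the bordism $Z$ deforms $\varphi_W$ to $\varphi_{W_0}$, and $h_F$ deforms $\varphi_{W_0}$ to $h$, both relative to the ends. So $\alpha_*[U]=0$, and the forms vanish on $\cL=\im\alpha^*\subset H$.

Let $\cA$ be the image of $H^{k+N}(P',P)$ in $H^k(W,D)$, and let $\cA'=\rho\cL$. Note that $j\cA\subset\cL$. We claim that $\cA'=\Ann\cA$. Lemma~\ref{lem:duality} gives this for the corresponding subspaces $\cA_0,\cA_0'$ of $W_0$. Let
\[
R\subset H^k(W_0,D)\oplus H^k(W,D),\qquad R'\subset H^k(W_0)\oplus H^k(W)
\]
be the images of $H^k(Z,D)$ and $H^k(Z)$. Lefschetz duality for $Z$ gives $R'=\Ann R$ under the difference of the cup product pairings. By Mayer-Vietoris, $\cA$ is the second projection of $R\cap(\cA_0\oplus H^k(W,D))$, and likewise for $\cA'$. Therefore
\[
\Ann\cA=\{y:(0,y)\in R'+(\cA_0'\oplus0)\}=\cA'.
\]

Now let $z\in\cL^\perp$. By \eqref{eqn:pairing}, $\rho z\in\Ann\cA=\rho\cL$. After subtracting an element of $\cL$, we may assume that $\rho z=0$, so that $z=jx$. Applying \eqref{eqn:pairing} again gives $x\in\Ann\cA'=\cA$, and hence $z\in\cL$. This proves that $\cL^\perp=\cL$.

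\emph{Step 3: Reduction to the kernel.} The adjoint of $\iota_W$ and the quotient $P\to Q$ define a map $\beta:U\to Q$. Proposition~\ref{prop:bordism}(2) says that $\beta_*[U]=0$. So the forms vanish on $I=\im\beta^*\subset H$.

In degrees above $N$, the map $\beta^*$ splits restriction from $U$ to $P$. Hence $j$ is injective and $H=I\oplus\im j$. By Proposition~\ref{prop:bordism}(3), $\rho I=g^*H^k(L_0)$. Equation~\eqref{eqn:pairing} now gives
\[
I^\perp=I\oplus j\bigl(\Ann g^*H^k(L_0)\bigr).
\]
The annihilator is Poincar\'e dual to $\ker g_*$. Thus $I^\perp/I$, with its induced forms, is the surgery kernel.

The radical of $H$ lies in $\cL^\perp=\cL$, so $(\cL\cap I^\perp)^\perp=\cL+I$. It follows that the image of $\cL\cap I^\perp$ in $I^\perp/I$ is its own orthogonal complement. For odd $k$, the form $q$ vanishes on it. The signature or Arf invariant is therefore zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffeo}]
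Part (2) follows from Propositions~\ref{prop:bordism} and \ref{prop:obstruction} and the $h$-cobordism theorem relative to $\Lambda$.

For part (1), Lemma~\ref{lem:equiv} lets us assume that the positive ends agree. The negative ends may differ, so we define $F$ only on the three sides of the square other than $\{t=t_-\}$. In its generating family space, collapse $\wh{\{x_0\}}$ and the two acyclic subspaces over the endpoints. Theorem~\ref{thm:glue} and \eqref{eqn:h} give the data (a) and (b) for this quotient.

To obtain (c), let $f$ be either negative end. It has no fiber critical points. Let $\psi_s$ be the flow of $V=\nabla_\eta f/|\nabla_\eta f|^2$. The vector fields $(\psi_s(\eta)-\eta)/s$ start at $V$, never vanish, and are constant outside a compact set for bounded $s$. Since $f\circ\psi_s=f+s$ and $f-A$ is bounded, $A$ is positive on them for large $s$. So $\partial_\eta f$ is homotopic to the constant $A$ through nowhere-zero maps, relative to infinity. Thus $\partial_\eta F$ extends over the fourth side of the square without zeros. Extend it generically over the interior, keeping it equal to $tA$ at infinity. The zero set is a compact framed manifold $W_0$ with boundary $D$.

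Proposition~\ref{prop:bordism} now applies. We can cancel the surgery obstruction by taking a boundary connected sum with a framed plumbing \cite{Bw}. This shows that $L_0$ is diffeomorphic to $L_1\#\Sigma$ for a homotopy sphere $\Sigma$. Since $L_1$ has non-empty boundary, $L_1\#\Sigma$ is diffeomorphic to $L_1$.
\end{proof}

\section{Examples}\label{sec:examples}

We associate a filling to a closed submanifold $J\subset\rr^d$. The filling remembers one suspension of the complement of $J$. Its generating family at infinity remembers only the isotopy class of $J$ in a manifold of much higher dimension. The local model is a version of Lagrangian surgery \cite{Po}, performed along the complement of $J$. Homogeneous families and rescaling are also used to construct embedded Lagrangians in \cite{OAI}.

\subsection{A Cubic Model}

Let $m=d+\ell$. For $\zeta=(w,u)\in\rr\times\rr^\ell$, put $C(\zeta)=\frac13w^3-w|u|^2$, and note that $|\nabla C|=|\zeta|^2$. Given a function $\kappa$ of $y=(x,\xi)\in\rr^d\times\rr^\ell$, consider the family
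\[
C(\zeta)-\Phi_\kappa(y,\zeta),\qquad\Phi_\kappa=\kappa(y)w-2\langle\xi,u\rangle.
\]
Its fiber critical set is
\[
L_\kappa=\{\xi=wu,\ \ \kappa(y)=w^2-|u|^2\}.
\]
On $L_\kappa$, the critical value is $-2C(\zeta)$ and the covector is $-w\,d\kappa+2\langle u,d\xi\rangle$.

Unless $\xi=0$ and $a\leq0$, the equations $wu=\xi$ and $w^2-|u|^2=a$ have exactly two solutions $\pm\zeta$. Take the one with $w>0$, and set $\Gamma(a,\xi)=C(\zeta)$. This function is homogeneous of degree $3/2$, and
\begin{equation}\label{eqn:Gamma}
d\Gamma=\tfrac12w\,da-\langle u,d\xi\rangle,\qquad\Gamma(0,\xi)=-\tfrac23|\xi|^{3/2}.
\end{equation}
For $\xi\neq0$, the map $a\mapsto\Gamma(a,\xi)$ is an increasing diffeomorphism of $\rr$. Put
\[
K=\{(x,0):\kappa(x,0)\leq0\},\qquad G(y)=\Gamma(\kappa(y),\xi)\quad\text{for }y\notin K.
\]

\begin{defn}
The function $\kappa$ is \dfn{admissible} if it is homogeneous of degree one outside a compact set, $0$ is a regular value of $\kappa(\cdot,0)$, and $G$ has no critical points.
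\end{defn}

For admissible $\kappa$, the family generates an embedded Lagrangian. Indeed, the defining equations of $L_\kappa$ are transverse in the variables $(\xi,\zeta)$ when $\zeta\neq0$, and in the variables $(x,\xi)$ when $\zeta=0$. Over a point outside $K$, there are two covectors $\pm2\,dG$, which are distinct. Over a point of $K$, we have $w=0$, and the covector determines $u$.

\begin{lem}\label{lem:type}
Let $\kappa$ be admissible and $\ell\geq2$. If $K\subset\rr^d$ is the complement of an open tubular neighborhood of a closed connected submanifold $J$ of codimension at least two, then
\[
L_\kappa\simeq\Sigma^\ell J\vee\Sigma K.
\]
\end{lem}

\begin{proof}
The hypersurface $L^0=\{w=0\}$ divides $L_\kappa$ into two parts $L^\pm=\{\pm w\geq0\}$. The interior of each projects diffeomorphically to $\rr^m\setminus K$, which is homotopy equivalent to the join $S^{\ell-1}*J=\Sigma^\ell J$. The projection also identifies the pushout $L^\pm\cup_{L^0}K$ with $\rr^m$. Hence
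\begin{equation}\label{eqn:split}
\widetilde H_*(L^0)\cong\widetilde H_*(L^\pm)\oplus\widetilde H_*(K).
\end{equation}
In particular, $L^0$ is connected and $L_\kappa$ is simply connected.

Setting $u=\sqrt{-\kappa}\,e_1$ defines a section $K\to L^0$. It is null-homotopic in $L^\pm$, since $L^\pm\cap\{u\in\rr_{\geq0}e_1\}$ projects homeomorphically onto a half-space of $\rr^d\times\rr e_1$. The two null-homotopies define a map $\Sigma K\to L_\kappa$. By \eqref{eqn:split} and Mayer-Vietoris, $L^-\vee\Sigma K\to L_\kappa$ is a homology equivalence, and so a homotopy equivalence.
\end{proof}

\begin{lem}\label{lem:satellite}
Let $\kappa_0$ and $\kappa_1$ be admissible and equal outside a compact set. Then some Legendrian in $J^1\rr^{m-1}$ has two gf-compatible fillings with the same ends, whose interiors are diffeomorphic to $L_{\kappa_0}$ and $L_{\kappa_1}$.
\end{lem}

\begin{proof}
Let $E(b,\eta)$, for $b\in\rr_+\times\rr^{m-1}$, generate the standard disk filling of the unknot, with $E=tA$ for small $t$; see \cite{BST}. Identify $\Sigma_E$ with $\rr^m$ so that, far out, the $t$-lines are rays and $t=|y|^{3/2}$. Choose a tubular retraction $\pi$ onto $\Sigma_E$, and a cutoff $\chi$ supported in the tube and equal to $1$ near $\Sigma_E$. For large $t$, take both to be compatible with dilation in $t$. This makes all estimates below uniform.

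Near $\Sigma_E$, the functions $(\pi,\partial_\eta E)$ are coordinates. So, for small $p\in T_y^*\rr^m$, the equations
\begin{equation}\label{eqn:weinstein}
\pi(b,\eta)=y,\qquad\partial_\eta E+p\circ\partial_\eta\pi=0
\end{equation}
have a unique nearby solution, and it is transverse. The map
\[
\Psi(y,p)=(b,\ \partial_bE+p\circ\partial_b\pi)
\]
pulls the Liouville form back to $dE+p\,dy$, and it embeds the zero section. It is therefore a symplectic embedding of a neighborhood of the zero section that is dilation invariant at infinity.

For small $\epsilon>0$, put
\[
F_i=E(b,\eta)+C(\zeta)-\epsilon\chi(b,\eta)\,\Phi_{\kappa_i}(\pi(b,\eta),\zeta).
\]
The equation $\partial_\zeta F_i=0$ gives $|\zeta|=O(\epsilon^{1/2}t^{1/3})$. Then $\partial_\eta F_i=0$ gives $|\partial_\eta E|=O(\epsilon^{3/2}t)$, so all fiber critical points lie near $\Sigma_E$, where $\chi=1$. There, the first equation is the fiber critical equation of $C-\epsilon\Phi_{\kappa_i}$, which generates $L_{\kappa_i}$ with its covectors scaled by $\epsilon^{3/2}$. The second is \eqref{eqn:weinstein}. Hence $F_i$ is a generating family for the image of this Lagrangian under $\Psi$.

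It remains to arrange the behavior at infinity. After substituting $t^{1/3}\zeta$ for $\zeta$, we have $F_i=t(A(\eta)+C(\zeta))+R_i$. The remainder $R_i$ vanishes for small $t$ and is linear in $t$ for large $t$. It is affine in $\zeta$, and compactly supported in the remaining variables. Since $|\nabla C|=|\zeta|^2$, we may cut off $R_i$ at large $|\zeta|$ without creating fiber critical points. The shear $\eta\mapsto\eta-C(\zeta)v_0$ then makes $F_i$ equal to $tA$ at infinity. With the same choices for $i=0,1$, the two families agree for small $t$ and for large $t$.
\end{proof}

\subsection{Admissible Functions from Submanifolds}

\begin{prop}\label{prop:admissible}
Let $J_0,J_1\subset\rr^d$ be diffeomorphic closed connected submanifolds of positive codimension. Suppose that $\ell\geq2$ and $d+\ell-1\geq2\dim J_i+2$. Then there are admissible functions $\kappa_0,\kappa_1$ that agree outside a compact set, such that $K_i$ is the complement of an open tubular neighborhood of $J_i$.
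\end{prop}

\begin{proof}
Choose a smooth radial function $\rho(\xi)\geq1$ that is non-decreasing in $|\xi|$, with $\rho(0)=1$ and $\rho=|\xi|$ for $|\xi|\geq2$. Let
\[
\gamma(\xi)=\tfrac13\xi_1\rho^{1/2}+b(\xi),
\]
where $b\geq0$ has compact support, $b=1$ for $|\xi|\leq2$, and $|db|<\frac13$. Then $\partial_{\xi_1}\gamma>0$ and $\gamma>-\frac23|\xi|^{3/2}$. By \eqref{eqn:Gamma}, the equation $\Gamma(a(\xi),\xi)=\gamma(\xi)$ defines a smooth function $a>0$. It is homogeneous of degree one for large $|\xi|$.

For $J=J_i$, choose a smooth function $\beta:\rr^d\to(-\infty,1]$ as follows. On a tubular neighborhood of $J$, it decreases radially from a Morse-Bott maximum $1$ along $J$ to the value $0$. It vanishes on the rest of a large ball. Outside that ball, it is a non-positive radial function, independent of $i$, that eventually equals $1-|X|$. We arrange that its only critical values are $0$ and $1$. Let $\chi$ be smooth and non-decreasing, with $\chi=0$ on $(-\infty,0]$ and $\chi(1)=1$. Define
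\[
\kappa(x,\xi)=(\beta(X)-1)\rho(\xi)+\chi(\beta(X))\,a(\xi),\qquad X=x/\rho(\xi).
\]

This function is homogeneous for large $|\xi|$, and equals $-|x|$ for large $|X|$. It has positive derivative in $\beta$, is negative at $\beta=0$, and is positive at $\beta=1$. So $0$ is a regular value of $\kappa(\cdot,0)$, and $K$ has the required form.

In the coordinates $(X,\xi)$, a critical point of $G$ must have $d\beta=0$. If $\beta=1$, then $G(X,\cdot)=\gamma$, which has no critical points. If $\beta=0$, then $\xi\neq0$ and $G(X,\xi)=\Gamma(-\rho(\xi),\xi)$, whose radial derivative is negative by \eqref{eqn:Gamma}. Thus $\kappa$ is admissible.

We now modify $\kappa_0$ so that it agrees with $\kappa_1$ at infinity. For large $|\xi|$, write $G_i=|\xi|^{3/2}g_i(X,\theta)$, where $\theta=\xi/|\xi|$. The functions $g_i$ on $\rr^d\times S^{\ell-1}$ are negative where $\beta\leq0$, and they agree outside a compact set. Along $J_i\times S^{\ell-1}$, we have $g_i=\theta_1/3$. Hence the only critical points in $\{g_i\geq0\}$ form the Morse-Bott maximum $J_i\times\{e_1\}$. It follows that $\{g_i\geq0\}$ is a closed tubular neighborhood of this submanifold.

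The embeddings $J_i\times\{e_1\}$ are homotopic, so they are isotopic by general position. Thus a compactly supported ambient isotopy carries $\{g_0\geq0\}$ to $\{g_1\geq0\}$. Following it by a linear interpolation, we obtain a path $g_s$ from $g_0$ to $g_1$. The path is constant outside a compact set $T$, and $0$ is a regular value of each $g_s$.

For large $|\xi|$, replace $G_0$ by
\[
|\xi|^{3/2}g_{s(|\xi|)}(X,\theta),
\]
where $s$ passes from $0$ to $1$ over a bounded interval, with $|\xi|\,s'(|\xi|)$ small. At the critical points of $g_s$ in $T$, the value $|g_s|$ is uniformly bounded below, so the derivative in $|\xi|$ is non-zero. Outside $T$ nothing has changed. Thus the new $G_0$ has no critical points. The change takes place where $\xi\neq0$, so $\Gamma(\kappa_0,\xi)=G_0$ determines a new admissible $\kappa_0$ with the same $K_0$. It agrees with $\kappa_1$ outside a compact set.
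\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Let $d=2r+1$ and $\ell=m-d\geq r-1\geq4$. In $S^d\subset\mathbb C^{r+1}$, consider
\[
J_0=S^1\times S^r\subset S^{r+2}\subset S^d,\qquad J_1=\{e^{i\theta}x:\theta\in\rr,\ x\in S^r\subset\rr^{r+1}\},
\]
where the first embedding is the standard one. The manifold $J_1$ is the mapping torus of the antipodal map, so it is diffeomorphic to $J_0$ because $r$ is odd. Remove a point of $S^d$ outside $J_0\cup J_1$. Proposition~\ref{prop:admissible} and Lemmas~\ref{lem:type} and \ref{lem:satellite} give fillings with the same ends and with
\[
L_i\simeq\Sigma^\ell(S^1\times S^r)\vee\Sigma(S^d\setminus J_i)\vee S^d.
\]
Since $\ell\geq r-1$ and $J_i$ has codimension $r$, both are $(r-1)$-connected.

The complement of $J_0$ is homotopy equivalent to the $(r-1)$-fold unreduced suspension of $S^1\sqcup S^r$. Hence $L_0$ is homotopy equivalent to a wedge of spheres.

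Every point of $S^d$ has the form $e^{i\theta}(x\cos s+iy\sin s)$, with $x,y$ real and orthonormal and $0\leq s\leq\pi/4$. Increasing $s$ retracts the complement of $J_1=\{s=0\}$ onto the unit tangent bundle $V=\{s=\pi/4\}$ of $S^r$. Write $TS^r=\nu\oplus\rr$. Collapsing the corresponding section of $V$ gives the Thom space $\Th(\nu)$. We obtain a map
\[
L_1\to\Sigma V\to\Sigma\Th(\nu)=\Th(TS^r)\simeq S^r\cup_{[\iota_r,\iota_r]}e^{2r}
\]
that is onto in $H_{2r}$. The Whitehead square $[\iota_r,\iota_r]$ is non-zero for $r\neq1,3,7$, by Adams \cite{Ad1}. So the generator of $H_{2r}(\Th(TS^r))$ is not spherical. The Hurewicz map of $L_1$ is therefore not onto, and $L_1$ is not homotopy equivalent to a wedge of spheres.
\end{proof}

\section{Lagrangian Homotopy Spheres}\label{sec:spheres}

A \dfn{tube} is a domain $T\subset\rr^N$ obtained from the half-space $\{\eta_N\leq0\}$ by attaching one standard trivial handle and applying a compactly supported isotopy. A generating family \dfn{of tube type} is defined on a bundle of tubes; on each fiber, it has $\partial T$ as a regular level set and equals $\eta_N$ at infinity. Stable tube bundles are classified by Waldhausen's space $\mathcal T$. We use the following results, for which \cite{AG} is a convenient reference.

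\begin{enumerate}
\item[(T1)] A Lagrangian homotopy sphere $\Sigma\subset T^*S^n$ has a generating family of tube type \cite{ACGK}.
\item[(T2)] There is a rational homotopy equivalence $BO\to\mathcal T$ \cite{Bo}. In particular, $\pi_n\mathcal T$ is torsion for odd $n$.
\item[(T3)] Give $S^n$ its bounding framing, and give $\Sigma$ the framing induced by its generating family. Then $[\Sigma]\in\pi_n^s$ is a multiple of the Hopf class in $\pi_1^s$ \cite{BW,AG}.
\end{enumerate}

\begin{prop}\label{prop:signature}
If $n\equiv3\pmod4$ and $n\geq7$, then a positive number of copies of the framed manifold $\Sigma$ bound a framed manifold of signature zero.
\end{prop}

\begin{proof}
Write $n+1=2k$. Let $j$ be the order of the tube bundle in $\pi_n\mathcal T$, and let $X$ be $S^{n+1}$ with $j$ open balls removed. Place the generating family of $\Sigma$ over each boundary sphere, using the boundary orientation. After stabilization, it extends to a family $F$ of tube type over $X$. Generically, $F$ generates an embedded Legendrian. Its fiber critical set $W$ is framed, and $\partial W$ consists of $j$ copies of $\Sigma$.

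Attach $\partial T\times[0,\infty)$ to each tube, and extend $F$ by the collar coordinate. Let $\delta$ be the untruncated difference function on the fiberwise square. For a complete metric, its fiberwise gradient is bounded away from zero outside a compact set. So the sets $\{a\leq\delta\leq b\}$ are again products outside compact sets. The chart near $W$ is the same as before. Choose $\omega$ larger than all fiberwise critical values of $\delta$.

On one tube, $F$ can be deformed, through functions with the same behavior at infinity, to have a single non-degenerate critical point. Its difference function then has a single critical point, of index $N$. Thus $\{-\omega<\delta\leq\omega\}$ fibers over the simply connected space $X$, and the fiber has the compactly supported cohomology of $\rr^N$. With rational coefficients, we obtain
\[
\cH_0(-\omega,\omega)\cong H^k(X,\partial X)=0.
\]
These are all the properties used in the proof of Lemma~\ref{lem:duality}. Hence $\cA'=\Ann\cA$, where $\cA$ and $\cA'$ are the images of $\cH_0(-\epsilon,\omega)$ and $\cH(-\epsilon,\omega)$.

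The subspaces $\cA$ and $\cA'$ are also the kernels of the connecting maps to $H_c^{k+N+1}(\{\epsilon<\delta\leq\omega\})$, taken over the interior of $X$ and over $X$, respectively. Since $\Sigma$ is an embedded Lagrangian, $\delta$ has no positive critical values over $\partial X$. The natural map between the two target groups is therefore an isomorphism. So the isomorphism $H^k(W,\partial W)\to H^k(W)$ takes $\cA$ to $\cA'$. Thus $\cA$ is its own orthogonal complement, and $W$ has signature zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Closed framed manifolds have signature zero. By Proposition~\ref{prop:signature} and additivity, it follows that \emph{every} framed manifold bounded by copies of $\Sigma$ has signature zero. Kervaire and Milnor \cite[Section 7]{KM} proved that a homotopy sphere of dimension $4i-1\geq7$ that bounds a framed manifold of signature zero is standard.

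By (T3), $2[\Sigma]=0$. Take a framed null-bordism of $\Sigma\sqcup\Sigma$, and attach a $1$-handle joining the boundary components. The result shows that $\Sigma\#\Sigma$ is standard.

Now let $n\equiv7\pmod8$. By \cite{EKS}, $\Sigma$ bounds a parallelizable manifold, so $[\Sigma]$ lies in the image of the $J$-homomorphism. In these dimensions, the complex $e$-invariant is injective on that image \cite{Ad2,Qu}. It vanishes on products of classes of positive degree \cite{Ad2}. So (T3) gives $[\Sigma]=0$. Hence $\Sigma$ itself bounds a framed manifold of signature zero, and it is standard.
\end{proof}

\end{document}
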